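\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\nat}{\mathsf{Nat}}
\newcommand{\s}{\mathsf{S}}
\newcommand{\rec}{\mathsf{Rec}}
\newcommand{\fst}{\mathsf{fst}}
\newcommand{\snd}{\mathsf{snd}}
\newcommand{\pred}{\mathsf{pred}}
\newcommand{\Path}{\mathsf{Path}}
\newcommand{\Barr}{\mathsf{Bar}}
\newcommand{\Fam}{\mathsf{Fam}}
\newcommand{\Pow}{\mathsf{Pow}}
\newcommand{\false}{\mathsf{false}}
\newcommand{\CCB}{\mathsf{CCB}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\real}{\mathrel{\triangleright}}
\newcommand{\code}[1]{\ulcorner #1\urcorner}

\begin{document}

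\title{An interpretation of set theory using bar recursion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Spector's theorem, system $T$ with bar recursion computes exactly the provably
total functions of classical analysis. We prove the corresponding theorem for set
theory. We extend the Calculus of Constructions with universes and natural numbers
by one recursion scheme, bar recursion along an arbitrary dependent tree. No axiom
of replacement, description, extensionality or excluded middle is added. With the
domain model of Coquand and Spiwack we show that the programs of this theory are
strongly normalising, and that closed programs of type $\nat$ evaluate to numerals.
We then interpret in it $\ZFC$ with any finite number of inaccessible cardinals.
The definable functions turn out to be exactly the provably total functions of
these set theories.
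\end{abstract}

\section*{Introduction}

Spector \cite{Spector} reduced the comprehension axiom of classical analysis to a
recursion equation: every function that analysis proves total can be written in
G\"odel's system $T$ with bar recursion. Howard \cite{Howard} related this equation
to Brouwer's bar induction, and Tait \cite{Tait} proved that it is normalising.
Berger \cite{Berger} obtained strong normalisation from a domain interpretation.
Coquand and Spiwack \cite{CS} built one untyped domain which serves for dependent
types as well, applied it to Martin-L\"of type theory with the double negation
shift, and suggested that it could also handle impredicative theories with bar
recursion. We ask how strong such a theory is, and whether the axiom of
Replacement can, like comprehension, be reduced to a recursion equation.

Zermelo set theory can be interpreted in the Calculus of Constructions with
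universes \cite{MiquelZ}. The interpretations of Replacement that we know of all
start from a logical or set-theoretic postulate. Werner \cite{Werner} assumes a
choice principle in the type theory. Miquel \cite{MiquelIZF} realises
intuitionistic $\ZF$ by strongly normalising terms, in a system extended with
subtyping principles designed for this purpose. Krivine \cite{Krivine} and
Moczyd{\l}owski \cite{Moc} attach programs to the axioms of set theory themselves.
Recently Carneiro \cite{Carneiro} proved the consistency of $\ZF$ in the Calculus
of Inductive Constructions from excluded middle alone, using the large elimination
of accessibility.

The contribution of this paper is to show that a recursion equation is enough.
Our theory $\CCB$ has dependent products and sums, natural numbers, a hierarchy
of universes of which the first is impredicative, and bar recursion along trees
whose branching may depend on the node. Let $\ZFC_n$ be $\ZFC$ with $n$
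inaccessible cardinals. We prove that the programs of $\CCB$ are {\em strongly}
normalising, and that the functions they define are {\em exactly} the provably
total functions of the theories $\ZFC_n$ (Theorem \ref{main}).

The lower bound combines two ideas. We interpret classical logic by forcing with
$\Sigma^0_1$ conditions, a method due to Coquand and Hofmann \cite{CH} which
refines Friedman's translation \cite{Friedman}; see also \cite{Avigad}. Our
conditions are arbitrary sequences of numbers, so that they are closed under
countable meets. This turns every classical well-ordering into a tree with an
explicit bar. By recursion along this tree we then build, for a level of the
cumulative hierarchy which is only {\em described} by a formula, a {\em small type}
of names for its elements. The idea of a recursion on descriptions which follows
all definable cofinal maps at once is Carneiro's \cite{Carneiro}.

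In the metatheory we fix inaccessible cardinals $\kappa_1<\kappa_2<\cdots$. Each
derivation will need only finitely many of them.

\section{Programs and their domain}

Programs are the terms of the untyped language of \cite{CS}: $\lambda$-calculus
with constructors $c$ and with defined constants $f$, given by left linear,
mutually disjoint rules on constructor patterns. Reduction is confluent. Our
constructors are $0,\nat,\UU_0,\UU_1,\dots$ (arity 0), $\s$ (arity 1) and
$\mathsf{Pair},\mathsf{Fun},\mathsf{Sig}$ (arity 2). We write $(x,y)$ for
$\mathsf{Pair}\ x\ y$ and $\overline{j}$ for $\s^j\,0$. The defined constants are
\[
\begin{array}{ll}
\fst\ (x,y)=x \qquad & \rec\ a\ f\ 0=a\\
\snd\ (x,y)=y & \rec\ a\ f\ (\s\ n)=f\ n\ (\rec\ a\ f\ n)
\end{array}
\]
and a constant $\Psi$ whose rules are given in Section \ref{specific}.

The domain $\DD$ of \cite{CS} consists of the filters, possibly empty, of formal
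neighbourhoods
\[
U,V::=\nabla\mid c\ U_1\dots U_k\mid U\to V\mid U\cap V.
\]
Here $\nabla$ is the least neighbourhood, the arrow is contravariant on the left,
and two neighbourhoods with different head constructors have meet $\nabla$. The
domain is ordered by inclusion, with $\bot=\emptyset$ and $\top={\uparrow}\nabla$.
Application is
\[
\alpha\,\beta=\{V\mid U\to V\in\alpha\text{ for some }U\in\beta\}.
\]
It is strict in both arguments, and $\top\beta=\top$ if $\beta\neq\bot$. We use the
following facts about the denotation $\sem{M}_\rho\in\DD$ of a program.

\begin{theorem}[{\cite[Section 2]{CS}}]\label{cs}\
\begin{enumerate}
\item An element of $\DD$ has exactly one of the following forms: $\bot$; $\top$;
$c\,\alpha_1\dots\alpha_k$, with $k$ the arity of $c$ and unique $c$ and
$\alpha_i\neq\bot$; or {\em functional}, that is, nonempty and generated by arrows.
\item $\sem{x}_\rho=\rho(x)$ and $\sem{N\,M}_\rho=\sem{N}_\rho\sem{M}_\rho$. If
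$\alpha\neq\bot$ then $\sem{\lambda x.M}_\rho\,\alpha=\sem{M}_{\rho,x=\alpha}$.
Moreover $\sem{N[M/x]}_\rho=\sem{N}_{\rho,x=\sem{M}_\rho}$.
\item The two sides of a rule have the same denotation in any environment which
avoids $\bot$. If $f$ has arity $k$ and $\alpha_1,\dots,\alpha_k\neq\bot$ match no
rule of $f$, then $\sem{f}\,\alpha_1\dots\alpha_k=\top$.
\item If $\sem{M}_\rho\neq\bot$ then $M$ is strongly normalising.
\end{enumerate}
\end{theorem}

One also reads from the intersection typing rules of \cite{CS} that an abstraction
or a partially applied constant denotes $\bot$ or a functional element, and that a
constructor with too many arguments denotes $\bot$.

\begin{lemma}\label{adequacy}
If $M$ is closed and $\sem{M}=\overline{j}$ then $M$ reduces to $\overline{j}$.
\end{lemma}

\begin{proof}
By strictness, no subterm of $M$ outside an abstraction denotes $\bot$. So
contracting a redex outside abstractions preserves the denotation. As $M$ is
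strongly normalising, we may assume that it has no such redex. For closed terms $N$
without such redexes we show by induction that $\sem{N}=c\,\alpha_1\dots\alpha_k$
implies $N=c\,N_1\dots N_k$; the lemma follows. By the remarks above, the only
case to exclude is that of a defined constant with at least its number of
arguments. These arguments match no rule, so by the induction hypothesis their
denotations match no rule. Then $\sem{N}$ is $\top$ or $\bot$.
\end{proof}

For a sequence $(\alpha_l)$ in $\DD$, let $\lim\alpha_l$ be the filter of the
neighbourhoods that belong to all but finitely many $\alpha_l$.

\begin{lemma}\label{limit}
We have $(\lim\alpha_l)(\lim\beta_l)\subseteq\lim(\alpha_l\,\beta_l)$. If $\beta$
is a principal filter then $(\lim\alpha_l)\,\beta=\lim(\alpha_l\,\beta)$.
\end{lemma}

\begin{proof}
The first claim follows from the definition of application. For the second,
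$V\in\alpha\,({\uparrow}U)$ holds if and only if $U\to V\in\alpha$.
\end{proof}

\section{Type theory with bar recursion}

\subsection{General Rules}

We start from the Calculus of Constructions with universes and sums, close to
that of \cite{Luo}, with natural numbers and small sums in the first universe.
Types are formed by the rules
\[
\nat:\UU_0\qquad\UU_k:\UU_{k+1}\qquad\frac{A:\UU_k}{A:\UU_{k+1}}\qquad
\frac{A:\UU_k\quad x{:}A\vdash B:\UU_0}{\Pi x{:}A.B:\UU_0}
\]
\[
\frac{A:\UU_k\quad x{:}A\vdash B:\UU_k}{\Pi x{:}A.B:\UU_k}\qquad
\frac{A:\UU_k\quad x{:}A\vdash B:\UU_k}{\Sigma x{:}A.B:\UU_k}
\]
in any context. We have the usual rules for variables, abstraction, application,
pairs, the projections $\fst$ and $\snd$, the constructors $0$ and $\s$, and the
dependent recursor $\rec$, which eliminates into every universe. Conversion is the
typed congruence generated by $\beta$ and the equations of the defined constants.

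As in \cite{Streicher,Hofmann}, each term former officially carries as annotations
the types and families involved in its rule. We do not write them. The {\em
program} of a term is obtained by erasing these annotations and reading
$\Pi x{:}A.B$ as $\mathsf{Fun}\ A\ (\lambda x.B)$ and $\Sigma x{:}A.B$ as
$\mathsf{Sig}\ A\ (\lambda x.B)$. We write $\sem{M}_\rho$ for the denotation of the
program of $M$.

The empty type is $\Pi X{:}\UU_0.X$, and $a=b$ is Leibniz equality on $\nat$, a
type in $\UU_0$. The theory contains Heyting arithmetic. For $a:C\,0$ and
$f:\Pi n{:}\nat.C\,(\s\ n)$ we put
\[
a::f\ =\ \lambda n.\,\rec\ a\ (\lambda i\,z.\,f\ i)\ n\ :\ \Pi n{:}\nat.C\,n,
\]
so that $(a::f)\,0$ converts to $a$ and $(a::f)\,(\s\ n)$ to $f\,n$. The type
$A+B=\Sigma n{:}\nat.(A::\lambda i.B)\,n$ has injections $\mathsf{inl},\mathsf{inr}$
and definition by cases.

\subsection{Specific Rules}\label{specific}

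Fix in some universe a type $X$ of nodes, a family $R\,x\,y$ of edges from $x$ to
$y$, and two families $K\,x$ and $P\,x$. Define
\[
\Path\ x=\Sigma f{:}\nat\to X.\ \Pi n{:}\nat.\ R\ ((x::f)\,n)\ (f\,n).
\]
The $n$th node of $\pi:\Path\ x$ is $\pi_n=(x::\fst\ \pi)\,n$. For $r:R\,x\,y$ and
$\pi:\Path\ y$ we have
\[
(y,r)*\pi\ =\ (y::\fst\ \pi,\ r::\snd\ \pi)\ :\ \Path\ x,
\]
whose nodes are $x,\pi_0,\pi_1,\dots$ The statement that $K$ bars $x$ is
\[
\Barr\ x=\Pi\pi{:}\Path\ x.\ \Sigma n{:}\nat.\ K\,\pi_n .
\]
The recursor has four parameters:
\[
\begin{array}{ll}
o:\Pi x.\ \Path\ x & m:\Pi x\,y.\ R\,x\,y\to K\,x\to K\,y\\
g:\Pi x.\ K\,x\to P\,x\qquad & h:\Pi x.\ (\Pi y.\ R\,x\,y\to P\,y)\to P\,x.
\end{array}
\]
A bar $Y:\Barr\ x$ restricts along $r:R\,x\,y$ to a bar $Y^{y,r}:\Barr\ y$, namely
\[
Y^{y,r}=\lambda\pi.\ \big((\lambda k.(0,m\,x\,y\,r\,k))::(\lambda n\,k.(n,k))\big)
\ (\fst\ z)\ (\snd\ z)
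\]
where $z$ stands for $Y\,((y,r)*\pi)$. We add a term former
$\Psi\ o\ m\ g\ h\ x\ Y\ n\ k:P\,x$, for $Y:\Barr\ x$, $n:\nat$ and
$k:K\,(o\,x)_n$. Leaving the four parameters implicit, its equations are
\[
\begin{array}{lcl}
\Psi\ x\ Y\ 0\ k&=&g\ x\ k\\
\Psi\ x\ Y\ (\s\ n)\ k&=&h\ x\ (\lambda y\,r.\ \Phi\ y\ Y^{y,r})
\end{array}
\]
where $\Phi\ x\ Y$ abbreviates
$\Psi\ x\ Y\ (\fst\,(Y(o\,x)))\ (\snd\,(Y(o\,x)))$. This completes the theory
$\CCB$.

Thus $\Phi:\Pi x.\ \Barr\ x\to P\,x$ proves monotone bar induction for an arbitrary
tree. As in Spector's scheme, it tests $Y$ on a default path, and it stops if the
bar is found at the current node. The unfolding is guarded by pattern matching on
the result of the test, as in \cite{Berger,CS}. What matters below is that
$R\,x\,y$ may depend on $x$ and may be undecidable, and that $P\,x$ may be large.

\section{Model and strong normalisation}

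\subsection{Model}

We use $\DD$-sets \cite{Streicher,Altenkirch}, as suggested in \cite{CS}, with two
additional components. The first accounts for open terms and the second for closed
terms.

\begin{definition}
A {\em $\DD$-set} $A$ consists of a set $|A|$, a relation $\alpha\real x$
(``$\alpha$ realises $x$'') between $\DD\setminus\{\bot\}$ and $|A|$ for which every
element has a realiser, a {\em point} $*_A\in|A|$ realised by $\top$, and a subset
of $|A|$ whose elements are called {\em proper}. It is {\em modest} if no $\alpha$
realises two elements, and {\em canonical} if moreover each element is the set of
its realisers.
\end{definition}

Let $B$ be a family of $\DD$-sets indexed by $|A|$.
\begin{itemize}
\item A function $f\in\prod_{x}|B_x|$ is realised by $\alpha$ if
$\alpha\beta\real f(x)$ whenever $\beta\real x$. The elements of $\Pi(A,B)$ are the
functions that have a realiser. The point is $x\mapsto *_{B_x}$. A function is
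proper if it preserves properness. Since $A$ has a point, a realiser is never
$\bot$.
\item The elements of $\Sigma(A,B)$ are the pairs $(x,y)$ with $y\in|B_x|$,
realised by $\alpha$ if $\fst\ \alpha\real x$ and $\snd\ \alpha\real y$. The point
is the pair of points. A pair is proper if both components are.
\item The elements of $\nat$ are the $\s^j\,0$ and the $\s^j\,\top$ of $\DD$, each
realised only by itself. They are principal filters. The point is $\top$ and the
proper elements are the numerals.
\item The elements of $\UU_0$ are the canonical $\DD$-sets, and for $k\geq1$ those
of $\UU_k$ are the $\DD$-sets in $V_{\kappa_k}$. Every element is proper and is
realised by every $\alpha\neq\bot$. The point is $\nat$.
\end{itemize}
A modest $\DD$-set has a canonical copy with the same realisers. Whenever one of
these operations yields a modest $\DD$-set we replace it by this copy, and we leave
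the bijection implicit. If all $B_x$ are modest then so is $\Pi(A,B)$, and so is
$\Sigma(A,B)$ if $A$ is modest too. Hence the universes satisfy the formation rules.

Each annotated term $M$ gets a value $[M]_\eta$ in an assignment $\eta$ of values
to its variables, in the usual set-theoretic way \cite{Streicher,Hofmann}. For
$\rec$ with result family $C$ we use its two equations and the clause that the value
at $\top$ is $*_{C(\top)}$. We say that $(\eta,\rho)$ {\em fits} $\Gamma$ if
$\rho(x)\real\eta(x)$ in $[A]_\eta$ for each $x{:}A$ of $\Gamma$.

\begin{theorem}\label{sound}
Let $(\eta,\rho)$ fit $\Gamma$. If $\Gamma\vdash M:A$ then $[A]_\eta$ is a
$\DD$-set and $[M]_\eta$ is an element of it realised by $\sem{M}_\rho$. This
element is proper if all the $\eta(x)$ are. Convertible terms have the same value.
\end{theorem}

\begin{proof}
By induction on derivations, using Theorem \ref{cs}. For an abstraction, the
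induction hypothesis says that $\sem{\lambda x.M}_\rho$ realises the function
$a\mapsto[M]_{\eta,x=a}$, which is therefore an element of the product. For
$\Pi x{:}A.B$ and $\Sigma x{:}A.B$ we need $\sem{\lambda x.B}_\rho\neq\bot$, and we
get it by giving $x$ the value $*_{[A]_\eta}$ and the realiser $\top$. For $\rec$ we
use induction on $j$ at $\s^j\,0$ and $\s^j\,\top$; no rule matches $\top$, so the
program returns $\top$ there, and $\top$ realises the point. The other rules of
Section 2.1 are immediate. This proves the theorem for derivations without $\Psi$.
The case of $\Psi$ is Lemma \ref{psi} below.
\end{proof}

\subsection{Interpretation of the recursor}

Fix values for $X,R,K,P$ and for $o,m,g,h$. The operations $(y,r)*\pi$ and
$Y^{y,r}$ are defined without $\Psi$, so they already have a meaning. A {\em state}
is a pair $(x,Y)$ with $x\in|X|$ and $Y\in|\Barr\ x|$. Its {\em counter} is the
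first component of $Y(o\,x)$. If the counter is of the form $\s\ n$, the {\em
successors} of the state are the $(y,Y^{y,r})$ with $y\in|X|$ and $r\in|R\,x\,y|$.
Otherwise it has no successor.

\begin{lemma}\label{wf}
There is no infinite sequence of states, each a successor of the preceding one.
\end{lemma}

\begin{proof}
Let $(x_l,Y_l)$ be such a sequence, with edges $r_l\in|R\,x_{l-1}\,x_l|$. Put
\[
\pi^l=(x_1,r_1)*\cdots*(x_l,r_l)*o\,x_l\ \in\ |\Path\ x_0|
\]
and let $n_l$ be the first component of $Y_0\,\pi^l$. Let $\pred$ be the denotation
of $0::\lambda n.n$. It maps $\s\ n$ to $n$ and fixes $0$ and $\top$. By the
definition of $Y^{y,r}$, the counter of $(x_l,Y_l)$ is $\pred^l\,n_l$.

Choose realisers $a_l$ of $x_l$ and $b_l$ of $r_l$. The two components of $\pi^l$
have realisers of the form
\[
e_l=a_1::\cdots::a_l::\gamma_l,\qquad e'_l=b_1::\cdots::b_l::\gamma'_l .
\]
For $l>j$ the components of $\pi^l$ take at $\s^j\,0$ the values $x_{j+1}$ and
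$r_{j+1}$, while $e_l$ and $e'_l$ take there the values $a_{j+1}$ and $b_{j+1}$. At
$\s^j\,\top$ the components take as values the points of $X$ and of $R\,*_X\,*_X$,
while $e_l$ and $e'_l$ take the value $\top$. None of these depends on $l$. So the
eventual values define a pair of functions $\pi$. The elements of $\nat$ being
principal, Lemma \ref{limit} shows that $(\lim e_l,\lim e'_l)$ realises $\pi$.
Hence $\pi\in|\Path\ x_0|$.

Let $n$ be the first component of $Y_0\,\pi$, and let $\upsilon$ realise $Y_0$. By
Lemma \ref{limit},
\[
n=\fst\,(\upsilon\,(\lim e_l,\lim e'_l))\subseteq
\lim\fst\,(\upsilon\,(e_l,e'_l))=\lim n_l .
\]
Since $n$ is principal, $n\subseteq n_l$ for all large $l$. For large $l$ we also
have $\pred^l\,n\in\{0,\top\}$, and both of these filters contain the neighbourhood
$0$. So the counter $\pred^l\,n_l$ contains the neighbourhood $0$. It is then not of
the form $\s\ n'$, and $(x_l,Y_l)$ has no successor, a contradiction.
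\end{proof}

\begin{lemma}\label{psi}
There is an interpretation of $\Psi$ which satisfies its equations, is realised by
its program, and maps proper arguments to proper values.
\end{lemma}

\begin{proof}
By Lemma \ref{wf} we may use induction on states. We define an element
$\Phi(x,Y)\in|P\,x|$ and prove at the same time that $\sem{\Phi\ x\ Y}_\rho$
realises it, for {\em every} choice $\rho$ of realisers of $o,m,g,h,x,Y$. Write
$Y(o\,x)=(n,k)$. For every such $\rho$, the last two arguments of $\Psi$ in
$\Phi\ x\ Y$ denote $n$ and a realiser of $k$.

If $n=\top$ we take $*_{P\,x}$, and the program denotes $\top$. If $n=0$ we take
$g\,x\,k$ and use the first rule. Otherwise, by the induction hypothesis, the
function $u$ which maps $y$ and $r$ to $\Phi(y,Y^{y,r})$ is realised by
$\sem{\lambda y\,r.\,\Phi\ y\ Y^{y,r}}_\rho$. So $u$ is an element of
$\Pi y.\,R\,x\,y\to P\,y$. We take $h\,x\,u$ and use the second rule.

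Now that $\Phi$ is defined at all states, the same three cases define
$\Psi\ x\ Y\ n\ k$ for arbitrary $n$ and $k$, and the equations hold by
construction. If the arguments are proper then the case $n=\top$ does not occur, and
$Y^{y,r}$ is proper when $y$ and $r$ are. The same induction shows that the value is
proper.
\end{proof}

\subsection{Strong normalisation and evaluation}

\begin{theorem}\label{sn}
If $\Gamma\vdash M:A$ then the program of $M$ is strongly normalising. If
$\vdash M:\nat$ then $[M]$ is a numeral and the program of $M$ reduces to it.
\end{theorem}

\begin{proof}
Give each variable the point of its type and the realiser $\top$. Then
$\sem{M}_\rho$ is a realiser by Theorem \ref{sound}, so it is not $\bot$, and
Theorem \ref{cs} applies. A closed term of type $\nat$ has a proper value, and this
value is equal to $\sem{M}$. We conclude by Lemma \ref{adequacy}.
\end{proof}

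So every closed term of type $\nat\to\nat$ {\em defines} a total recursive
function. We identify a primitive recursive function with its usual definition by
$\rec$.

\begin{corollary}\label{truth}
The empty type has no closed term. If $t$ is primitive recursive and
$\vdash M:\Pi x{:}\nat.\Sigma y{:}\nat.\ t\,x\,y=0$, then for each $i$ the value of
$\fst\,(M\ \overline{i})$ is a numeral $\overline{j}$ with $t(i,j)=0$.
\end{corollary}

\begin{proof}
Some elements of $\UU_0$ have no proper element, so the empty type has none. Every
function from $|\nat|$ to $|\UU_0|$ is a proper element of $\nat\to\UU_0$. Hence
$a=b$ has a proper element only if $a$ and $b$ have the same value. Closed terms
have proper values.
\end{proof}

\section{An interpretation of classical logic}

Everything in this section and the next, up to Theorem \ref{lower}, is constructed
inside $\CCB$.

\subsection{Forcing}

A {\em condition} is an element of $C=\nat\to\nat$. It is {\em refuted} if it takes
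the value $0$. We define
\[
Z\,p=\Sigma n{:}\nat.\ p\,n=0,\qquad q\le p\ =\ Z\,p\to Z\,q,\qquad
\Omega=C\to\UU_0 .
\]
Thus $C$, $Z\,p$ and $q\le p$ are in $\UU_0$, and $\Omega$ is in $\UU_1$.

{\em Formulas} are generated from the terms $b:\Omega$ and a symbol $\false$ by
implication and by quantifiers $\forall x{:}A$, where $A$ is any type in the current
context. The other connectives have their classical definitions. For each formula
$\varphi$ we define a type $p\Vdash\varphi$, which is in $\UU_0$ by impredicativity:
\[
\begin{array}{lcl}
p\Vdash b&=&\Pi q\,r{:}C.\ q\le p\to q\le r\to b\,r\to Z\,q\\
p\Vdash\false&=&Z\,p\\
p\Vdash\varphi\Rightarrow\psi&=&\Pi q{:}C.\ q\le p\to(q\Vdash\varphi)\to(q\Vdash\psi)\\
p\Vdash\forall x{:}A.\varphi&=&\Pi x{:}A.\ p\Vdash\varphi .
\end{array}
\]
A formula is {\em valid} if we have a term of type $\Pi p{:}C.\ p\Vdash\varphi$. We
put $\code{\varphi}=\lambda r.(r\Vdash\neg\varphi):\Omega$, and we write $x\doteq y$
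for $\forall Q{:}A\to\Omega.\ Q\,x\Rightarrow Q\,y$.

\begin{lemma}\label{logic}
If $q\le p$ and $p\Vdash\varphi$ then $q\Vdash\varphi$. A refuted condition forces
every formula. The rules of classical natural deduction are sound. The formulas
$\code{\varphi}\Leftrightarrow\varphi$ are valid, and so are Peano's axioms for
$(\nat,\doteq)$, with induction for all formulas.
\end{lemma}

\begin{proof}
The first two claims follow by induction on $\varphi$. They give the intuitionistic
rules as for any Kripke model. The validity of $\neg\neg\varphi\Rightarrow\varphi$
is clear for $\false$ and is preserved by $\Rightarrow$ and $\forall$, so it is
enough to check it for an atom $b$. Let $p\Vdash\neg\neg b$, $q\le p$, $q\le r$ and
$b\,r$. Any $q'\le q$ which forces $b$ is refuted, because $q'\le r$. So
$q\Vdash\neg b$, and $Z\,q$ follows.

By monotonicity, $p\Vdash\code{\varphi}$ says that every $q\le p$ which forces
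$\neg\varphi$ is refuted, that is, $p\Vdash\neg\neg\varphi$. Induction is proved by
$\rec$ on the family $p\Vdash\varphi(n)$. The successor is injective since it has a
left inverse, and it avoids $0$ since a predicate can be defined by cases.
\end{proof}

We may therefore reason in classical higher-order logic, with all types as sorts and
with full comprehension. We shall not use choice or description in this logic.

\subsection{Recursion along a classical well-ordering}

Fix a type $T$ and $k\geq1$. A {\em $k$-family} is an element of
$\Fam_k=\Sigma A{:}\UU_k.\ A\to T$; we write $c\,a$ for the member of $c$ with index
$a$. The union of $k$-families $c_i$ over $i:I$, with $I:\UU_k$, is the $k$-family
indexed by the sum of their index types. The formula $c\subseteq c'$ is
$\forall a\,\exists a'.\ c\,a\doteq c'\,a'$.

The next lemma is our only use of bar recursion.

\begin{lemma}\label{recursion}
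Let $d'\prec d$ and $G(d,c)$ be formulas, with $d,d':T$ and $c:\Fam_k$, and let
$F:T\to(T\to\Fam_k)\to\Fam_k$. Assume that the following are valid:
\begin{enumerate}
\item $\forall f{:}\nat\to T.\ \neg\forall n.\ f\,(\s\ n)\prec f\,n$;
\item $\forall d\,c\,c'.\ c\subseteq c'\Rightarrow G(d,c)\Rightarrow G(d,c')$;
\item $\forall d\,H.\ (\forall d'.\ d'\prec d\Rightarrow G(d',H\,d'))\Rightarrow
G(d,F\,d\,H)$.
\end{enumerate}
Then $\forall d\,\exists c.\ G(d,c)$ is valid.
\end{lemma}

\begin{proof}
We apply $\Phi$ with $X=C\times T$ and
\[
\begin{array}{lcl}
R\,(p,d)\,(q,d')&=&(q\le p)\times(q\Vdash d'\prec d)\\
K\,(p,d)&=&Z\,p\\
P\,(p,d)&=&\Sigma c{:}\Fam_k.\ p\Vdash G(d,c).
\end{array}
\]
The condition $\lambda n.0$ is refuted, so every node has an edge to
$(\lambda n.0,d)$. This gives the default path $o$. The term $m$ is the definition
of $q\le p$. For $g$ we take any family, since a refuted condition forces everything.

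For $h$, we are given $(p,d)$ and, for each $(q,d')$ and $r:R\,(p,d)\,(q,d')$, a
family $c_{q,d',r}$ with $q\Vdash G(d',c_{q,d',r})$. Let $H\,d'$ be the union of the
$c_{q,d',r}$ over all $(q,r)$. The pairs $(q,r)$ form a type in $\UU_0$, so $H\,d'$
is a $k$-family. If $q\le p$ and $q\Vdash d'\prec d$ then $q\Vdash G(d',H\,d')$ by
(2). Thus $p$ forces the premise of (3), and we return $F\,d\,H$.

It remains to prove $\Barr\ x$ for every $x$. Take a path with nodes $(p_n,d_n)$.
With a pairing function on $\nat$, define a condition $p$ by
$p\,\langle n,i\rangle=p_n\,i$. Then $p\le p_{n+1}$ and
$p_{n+1}\Vdash d_{n+1}\prec d_n$ for all $n$. Hence
$p\Vdash\forall n.\ d_{n+1}\prec d_n$, and by (1) we obtain an element of $Z\,p$. Its
first component $\langle n,i\rangle$ gives a number $n$ together with a proof of
$Z\,p_n$, as required.

So $\Phi$ yields, for all $p$ and $d$, a family $c$ with $p\Vdash G(d,c)$.
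\end{proof}

\section{Application to set theory}

Fix a number $N\geq2$. The lemmas of this section are stated and proved in the
classical logic of Lemma \ref{logic}. We say explicitly when an object has to be
given by a term.

\subsection{Sets and levels}

We represent sets by pointed graphs, following Aczel \cite{Aczel} and Miquel
\cite{MiquelZ}. Let
\[
W_k=\Sigma A{:}\UU_k.\ (A\to A\to\Omega)\times A\ :\ \UU_{k+1}
\]
and $W=W_N$. We regard $W_k$ as a part of $W$ for $k<N$. The middle component says
which nodes are children of which, and the last one is the root. Let $x/a$ be the
graph $x$ with its root moved to $a$. Write $x\simeq y$ if some bisimulation relates
the roots of $x$ and $y$, and $x\in y$ if $x\simeq y/a$ for a child $a$ of the root
of $y$. Then $\simeq$ is an equivalence relation, $\in$ respects it, and two graphs
with the same elements are equivalent. We call the elements of $W$ {\em sets} and use
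$\simeq$ as their equality. A {\em class} is a predicate on $W$ which respects
$\simeq$.

\begin{lemma}\label{sets}
For $I:\UU_N$, $f:I\to W$ and $Q:I\to\Omega$, there is a term of type $W$ whose
elements are exactly the sets $f\,i$ such that $Q\,i$. Consequently $W$ has pairs,
unions and power sets, and every subclass of a set is a set. For $k<N$ there is a
set $s_k$ whose elements are the sets equivalent to an element of $W_k$.
\end{lemma}

\begin{proof}
Let $A_i$ be the type of nodes of $f\,i$ and $a_i$ its root. Take the type of nodes
$\nat+\Sigma i{:}I.A_i$, with root $\mathsf{inl}\ 0$. The children of the root are
the $\mathsf{inr}\,(i,a_i)$ with $Q\,i$. The children of $\mathsf{inr}\,(i,a)$ are the
$\mathsf{inr}\,(i,a')$ with $a'$ a child of $a$ in $f\,i$. For each $i$ the graph of
the map $a\mapsto\mathsf{inr}\,(i,a)$ is a bisimulation, which proves the first claim.

For pairs take $I=\nat$. For subclasses of $x$ and for its union, take as $I$ the type
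$A$ of nodes of $x$, with $f\,a=x/a$. For the power set take $I=A\to\Omega$, let
$f\,Q'$ be the set of the $x/a$ with $Q'\,a$, and keep the subsets of $x$. For $s_k$
take $I=W_k$.
\end{proof}

For a set $x$ let $x^+=\{z\mid\exists u\in x.\ z\subseteq u\}$, a subset of
$\mathcal{P}(\bigcup x)$. The {\em levels} form the least class which contains $x^+$
whenever it contains all elements of $x$. They are the stages $V_\alpha$ of the
cumulative hierarchy that exist in $W$, and their elementary theory does not need
Replacement \cite{Scott}. By induction, a level $v$ is transitive and well-founded,
contains all subsets of its elements, and is equal to $x^+$ where $x$ is the set of
levels in $v$. A double induction then shows that the levels are well-ordered by
$\in$. The successor of a level $u$ is $\mathcal{P}(u)=\{u\}^+$.

\begin{lemma}\label{unbounded}
No set includes all levels.
\end{lemma}

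\begin{proof}
Otherwise the levels form a subset $x$ of a power set. Then $x^+$ is a level, so
$x^+\in x\subseteq x^+$, which contradicts well-foundedness.
\end{proof}

\subsection{Small families of names}

We use the families of Section 4.2 with $T=W\to\Omega$. We say that $d:T$ {\em
names} $x$ if $\forall y.\ d\,y\Leftrightarrow y\simeq x$. If a formula $\varphi(y)$
defines a set, then the term $\lambda y.\code{\varphi(y)}$ names that set. This term
can be formed whether or not $\varphi$ defines a set. A family {\em covers} $v$ if
each element of $v$ is named by one of its members.

\begin{lemma}\label{cover}
Let $1\le k<N$.
\begin{enumerate}
\item There is a term $c_0:\Fam_k$ which covers $s_{k-1}$.
\item There is a term $\Pow:\Fam_k\to\Fam_k$ such that $\Pow\ c$ covers
$\mathcal{P}(w)$ whenever $c$ covers $w$.
\item A transitive set covered by a $k$-family is included in $s_k$.
\end{enumerate}
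\end{lemma}

\begin{proof}
(1) Take the index type $W_{k-1}:\UU_k$ and the names $\lambda y.\code{y\simeq x}$.

(2) If $c$ is indexed by $A$, then $\Pow\ c$ is indexed by $A\to\Omega$, which is in
$\UU_k$. Its member at $Q$ is the description of the set whose elements are the sets
named by some $c\,a$ with $Q\,a$. A subset $z$ of $w$ is named at the index
$\lambda a.\code{c\,a\text{ names an element of }z}$.

(3) Let $c$, indexed by $A$, cover the transitive set $v$. Make $a'$ a child of $a$
when $c\,a'$ and $c\,a$ name sets $x'$ and $x$ with $x'\in x$. Given $x\in v$, relate
$a:A$ to a node $b$ of $x$ when $x/b\in v$ and $c\,a$ names $x/b$. This is a
bisimulation, because $v$ is transitive and covered by $c$. So $x$ is equivalent to a
graph with nodes $A$.
\end{proof}

Since we can quantify over predicates on $\nat\times(\nat\to W)$, we can define a
satisfaction predicate for first-order formulas over the structure formed by $W$,
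$\in$ and the class of levels, with $\simeq$ as equality. {\em Definable} refers to
this structure.

\begin{definition}
A level $v$ is {\em reachable from} a level $u\in v$ if every element of $v$ is
included in a level $w\in v$ which is definable from $v$ and some subset of $u$. It
is {\em reachable} if it is reachable from some level $u\in v$.
\end{definition}

\begin{lemma}\label{small}
Let $1\le k<N$. Call a level $v$ {\em low} if every level $w\subseteq v$ is reachable
or included in $s_{k-1}$. Then every low level is included in $s_k$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{recursion}. Let $d'\prec d$ say that $d'$ and $d$ name levels
$v'$ and $v$ with $v'\in v$. Let $G(d,c)$ say that if $d$ names a low level then $c$
covers that level. Hypothesis (1) holds because the levels are well-ordered, and (2)
is clear.

We define the term $F\,d\,H$. Let $d_*$ be the description of the least level from
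which the level named by $d$ is reachable. Put $c=\Pow\,(H\,d_*)$, and let $A$ be its
index type. For $e:\nat$ and $a:A$, let $d_{e,a}$ hold of $w$ when there are $v$
named by $d$ and $z$ named by $c\,a$ such that the formula with code $e$ is satisfied
by $(w,v,z)$. Put
\[
F\,d\,H\ =\ c_0\ \cup\bigcup_{e:\nat,\ a:A}\Pow\,(H\,d_{e,a}).
\]
This is a $k$-family.

To check (3), assume that $G(d',H\,d')$ holds for all $d'\prec d$, and that $d$ names
a low level $v$. The levels in $v$ are low too. If $v\subseteq s_{k-1}$ then $c_0$
covers $v$. Otherwise $v$ is reachable, and $d_*$ names a level $u\in v$ from which
it is reachable. So $H\,d_*$ covers $u$, and $c$ covers $\mathcal{P}(u)$. Let
$x\in v$. Then $x\subseteq w$ for a level $w\in v$ defined by some formula $e$ from
$v$ and some $z\subseteq u$. Take $a$ such that $c\,a$ names $z$. Then $d_{e,a}$ names
$w$, so $H\,d_{e,a}$ covers $w$, and a member of $\Pow\,(H\,d_{e,a})$ names $x$.

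Every set $v$ has the name $\lambda y.\code{y\simeq v}$. So by Lemma \ref{recursion}
every low level is covered by a $k$-family, and Lemma \ref{cover} applies.
\end{proof}

\subsection{Inaccessible cardinals}

\begin{lemma}\label{zf}
A nonempty unreachable level $v$ is a limit level, and $(v,\in)$ is a model of $\ZF$.
\end{lemma}

\begin{proof}
If $v=\mathcal{P}(u)$ for a level $u$, then $u=\bigcup v$ is definable from $v$, and
$v$ is reachable. So $v$ is a limit. The finite levels $\mathcal{P}^n(\emptyset)$ are
definable, so $v$ contains a level that is not one of them. Hence $v$ satisfies all
axioms of $\ZF$ except perhaps Replacement.

Let $a\in v$, and let $f$ be a function from $a$ to $v$ definable over $(v,\in)$
from a parameter $b\in v$. Take a level $u\in v$ which includes each of the ordered
pairs $\langle x,b\rangle$ with $x\in a$. The least level $w_x$ which includes $f(x)$
belongs to $v$, and it is definable from $v$ and $\langle x,b\rangle$. As $v$ is not
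reachable from $u$, the $w_x$ are bounded by a level $w\in v$. The image of $f$ is
then a subset of $\mathcal{P}(w)$, so it belongs to $v$.
\end{proof}

\begin{lemma}\label{chain}
There are nonempty unreachable levels $v_1\in v_2\in\dots\in v_{N-1}$.
\end{lemma}

\begin{proof}
Let $1\le k<N$. By Lemmas \ref{unbounded} and \ref{small} some level is not low for
$k$; let $v_k$ be the least one. It is unreachable and not included in $s_{k-1}$. By
Lemma \ref{zf} it is the union of the smaller levels. These are low, so
$v_k\subseteq s_k$. Since $v_{k+1}\not\subseteq s_k$, we have $v_k\in v_{k+1}$.
\end{proof}

\begin{lemma}\label{inacc}
Let $v\in v'$ be nonempty unreachable levels, and let $\kappa$ be the set of ordinals
in $v$. Then $\kappa$ is inaccessible in the constructible universe $L^{v'}$ of $v'$.
\end{lemma}

\begin{proof}
Let $\theta(f,\kappa)$ be the formula of set theory saying that $f$ maps an ordinal
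below $\kappa$ cofinally into $\kappa$, and is the $<_L$-least constructible such map.
Suppose that $\kappa$ is singular in $L^{v'}$. Then $v'$ satisfies
$\exists!f.\ \theta(f,\kappa)$. Take the least level which contains $\kappa$ and
satisfies this formula, and let $f$ be its witness. Then $f$ is definable from $v$.
The first half of $\theta$ is bounded, so $f$ really maps some $\beta<\kappa$
cofinally into $\kappa$.

Let $u\in v$ be a level which includes $\beta$. Each $\xi<\beta$ is a subset of $u$,
and the least level including $f(\xi)$ is definable from $v$ and $\xi$. These levels
are cofinal among the levels in $v$. So $v$ is reachable from $u$, a contradiction.

Thus $\kappa$ is an uncountable regular cardinal in $L^{v'}$. If it were a successor
cardinal there, then $L_\kappa$ would have a largest cardinal, by condensation. But
$L_\kappa=L^v$ is a model of $\ZF$. So $\kappa$ is a regular limit cardinal in
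$L^{v'}$, and it is inaccessible there by the generalised continuum hypothesis.
\end{proof}

\subsection{Extraction of programs}

\begin{theorem}\label{lower}
Let $t$ be primitive recursive. If $\ZFC_n$ proves $\forall x\,\exists y.\ t(x,y)=0$,
then $\CCB$ has a closed term of type $\Pi x{:}\nat.\Sigma y{:}\nat.\ t\,x\,y=0$.
\end{theorem}

\begin{proof}
Take $N=n+2$. By Lemmas \ref{zf}, \ref{chain} and \ref{inacc}, it is valid that
$L^{v_{n+1}}$ is a transitive model of $\ZFC_n$. Its natural numbers satisfy induction
for all classes, by well-foundedness and Lemma \ref{sets}. By Dedekind's theorem
they are isomorphic to $\nat$, and the isomorphism respects primitive recursive
functions. Relativising the given proof to this model, we find that
$\forall x\,\exists y.\ t\,x\,y\doteq0$ is valid.

We now leave the classical logic. Given $x:\nat$, consider the condition $p=t\,x$. For
each $y$, either $t\,x\,y$ is $0$, and then $p$ is refuted, or it is a successor. In
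both cases $p\Vdash\neg\,(t\,x\,y\doteq0)$. So $p$ forces both
$\forall y.\neg\,(t\,x\,y\doteq0)$ and its negation, and hence $p\Vdash\false$. This is
the type $\Sigma y{:}\nat.\ t\,x\,y=0$.
\end{proof}

Putting this together with Section 3, we obtain the main result.

\begin{theorem}\label{main}
The programs of $\CCB$ are strongly normalising. A function is definable in $\CCB$ if
and only if it is a provably total recursive function of $\ZFC_n$ for some $n$. The
theories $\CCB$ and $\bigcup_n\ZFC_n$ prove the same $\Pi^0_2$ sentences and are
equiconsistent.
\end{theorem}

\begin{proof}
The first claim is Theorem \ref{sn}. A derivation mentions finitely many universes, so
for a given derivation the arguments of Section 3 are carried out in some $\ZFC_n$. By
Theorem \ref{sn}, if $\vdash M:\nat\to\nat$ then some $\ZFC_n$ proves that
$M\ \overline{i}$ reduces to a numeral for every $i$. By Corollary \ref{truth}, a
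$\Pi^0_2$ theorem of $\CCB$ is a theorem of some $\ZFC_n$. Theorem \ref{lower} is the
converse. Both translations of proofs are primitive recursive, and the case of the
sentence $1=0$ gives equiconsistency.

Finally let $f$ be provably total in $\ZFC_n$. By Kleene's normal form there are
primitive recursive $t$ and $u$ such that $\ZFC_n$ proves
$\forall x\,\exists y.\ t(x,y)=0$, and $f(x)=u(y)$ whenever $t(x,y)=0$. Let $M$ be the
term given by Theorem \ref{lower}. By Corollary \ref{truth} and Theorem \ref{sn}, the
term $\lambda x.\,u\,(\fst\,(M\,x))$ defines $f$.
\end{proof}

\section*{Conclusion}

Bar recursion over system $T$ accounts for comprehension. Over an impredicative theory
with universes, its dependent form accounts for Replacement and for inaccessible
cardinals. The domain of \cite{CS} needed no change to reach this strength: the only
argument specific to the recursor is the continuity argument of Lemma \ref{wf}.

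The lower bound uses only the type of $\Phi$, so it applies as well to monotone bar
induction taken as an axiom with values in arbitrary types. It uses two features of our
theory. The type $Z\,p$ lies in the impredicative universe and still has a first
projection, and the edges of the tree in Lemma \ref{recursion} depend on the node. We
have not determined the strength of the theory when $R\,x\,y$ is required to be
independent of $x$, as in Spector's original scheme. Our result also leaves open whether
the Calculus of Inductive Constructions, with neither excluded middle nor bar recursion,
proves the consistency of $\ZF$.

We made no attempt to economise on universes. It would be interesting to match the two
hierarchies level by level, and in particular to isolate a fragment whose definable
functions are those of $\ZFC$ itself.

\end{document}
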